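\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition1}[theorem]{Definition}
\newtheorem{example1}[theorem]{Example}
\newtheorem{remark1}[theorem]{Remark}
\newenvironment{definition}{\begin{definition1}\rm}{\hfill$\triangle$\end{definition1}}
\newenvironment{example}{\begin{example1}\rm}{\hfill$\triangle$\end{example1}}
\newenvironment{remark}{\begin{remark1}\rm}{\hfill$\triangle$\end{remark1}}
\newenvironment{proof}[1][Proof]{\par\medskip\noindent{\it #1:}\quad}{\hspace*{\fill}$\Box$\par\medskip}

\title{Coupled cell networks: \\ synchrony, recurrence and the closing lemma}
\author{Claude}
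\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the closing lemma fails for smooth coupled cell networks. For a large class of strongly connected semigroup networks, including that of two identical cells, we construct an admissible vector field with a recurrent point near which no $C^r$-close admissible vector field has a periodic orbit, for some finite $r$. All we use about the perturbations is that they preserve one synchrony space. The same example therefore disproves the $C^\infty$ closing lemma for flows on compact manifolds with boundary and for flows with a reflection symmetry. The proof combines local normal forms with the renormalization of an adding machine that small perturbations can destroy, but cannot make periodic.
\end{abstract}

\section{Introduction}
Models of neurons, genes, lasers and power stations are often assembled from identical units that influence each other along the arrows of a graph. Such models are known as coupled cell networks \cite{GS}. In the homogeneous case they read
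\begin{equation}\label{net}
\dot x_i=f(x_{\sigma_1(i)},\ldots,x_{\sigma_n(i)})\quad\mbox{for } 1\le i\le N,
\end{equation}
where the maps $\sigma_j:\{1,\ldots,N\}\to\{1,\ldots,N\}$ encode the graph.

A central aim of the theory is to find out which facts about generic vector fields remain true when only $f$ may be perturbed. This is a real restriction, because (\ref{net}) can have synchrony spaces: subspaces, defined by equalities between cells, that are invariant for every $f$. For the local theory, Rink and Sanders \cite{RS} found that the equations (\ref{net}) form a Lie algebra when the $\sigma_j$ form a semigroup, so that normal forms retain the network structure and its synchrony spaces. Center manifold reduction was carried over in \cite{NRS}. The global theory has concentrated on periodic orbits, their patterns of synchrony and analogues of the Kupka--Smale theorem, see \cite{Stewart} and, for symmetric systems, \cite{Field}. To pass from periodic orbits to general recurrent motion, one needs to answer the following question:
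\begin{center}
{\it Can a recurrent orbit of (\ref{net}) be closed by an arbitrarily small change of $f$?}
\end{center}
For vector fields without special structure, Pugh's closing lemma \cite{Pugh}, \cite{PR} says that this can be done in the $C^1$ topology. The same question in the $C^r$ topology is the version for flows of the tenth problem on Smale's list \cite{Smale}. We show that for networks the answer is negative:
\begin{center}
{\it The $C^\infty$ closing lemma is false for coupled cell networks.\\ It already fails for two identical cells.}
\end{center}
The obstruction is synchrony alone. Our example cannot be closed by any small perturbation that keeps one given submanifold invariant. Taking this submanifold to be a boundary, we also obtain:
\begin{center}
{\it The $C^\infty$ closing lemma is false for flows on every compact manifold\\ of dimension at least $8$ with nonempty boundary.}
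\end{center}

It is not surprising that some \emph{nonwandering} points of a network cannot be closed. Synchrony spaces support robust attracting heteroclinic cycles \cite{AADF}, and the points of such a cycle are nonwandering. Our point is of a different kind. It is recurrent, it lies outside the invariant submanifold, and it can be closed by a $C^1$-small perturbation.

The closest earlier results that we know are two counterexamples. Gutierrez \cite{Gut} constructed a flow on a punctured torus that cannot be closed by perturbations that are small in the Whitney $C^2$ topology. This topology lets one prescribe how fast a perturbation decays at the puncture. Herman \cite{Herman} found Hamiltonian flows that cannot be closed by smooth Hamiltonian perturbations. Here we use the ordinary $C^r$ topology on a compact set, and no volume or symplectic form is preserved. For positive results in high smoothness, see \cite{AI} and \cite{GanShi}.

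The idea of the proof is as follows. An orbit that returns close to an earlier position is sent along a heteroclinic connection inside the synchrony space. On the way its displacement is magnified, inspected and shrunk back. The amount of magnification is remembered by the distance to the synchrony space, and an admissible perturbation can change this distance only by a factor close to one. We design the inspection so that an orbit can only stay near a certain Cantor set by counting in base nine. A periodic orbit would then have a period, counted in returns, that is divisible by every power of nine.

The robustness of connections inside invariant subspaces is a familiar fact \cite{Field}, \cite{AADF}. The renormalization of an adding machine goes back to the theory of period doubling \cite{Feig}, and we assemble the flow from linear boxes and tubes as one does for the geometric Lorenz attractor \cite{GW}. The new ingredient is the rigidity statement of Proposition \ref{rigid}.

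The paper is arranged as follows. In Section \ref{secnet} we state our results and reduce them to one theorem about vector fields tangent to a subspace. Sections \ref{secmachine} and \ref{secrigid} introduce a planar map and prove that it is rigid. In Section \ref{secfield} we realize this map by a flow, and in Section \ref{secnf} we use normal forms to describe all nearby flows. Section \ref{secrenorm} contains the renormalization that completes the proof.

We leave the following questions unanswered:
\begin{itemize}
\item[{\bf 1.}] Smale's problem in its original form, on a closed manifold and without any constraint. Our proof makes essential use of the invariant submanifold.
\item[{\bf 2.}] The analogue of our results for discrete time.
\item[{\bf 3.}] The smallest dimension and the smallest $r$ for which closing fails. Our $r$ is finite but not explicit.
\end{itemize}

\section{Networks and synchrony spaces}\label{secnet}
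We use the setting of \cite{RS}. A network is a collection $\Sigma=\{\sigma_1,\ldots,\sigma_n\}$ of maps of the set of cells $\{1,\ldots,N\}$. The cells take values in a finite dimensional real vector space $V$. For smooth $f:V^n\to V$, the right hand side of (\ref{net}) is denoted $\gamma_f$ and is called an \emph{admissible} vector field.

We say that $\Sigma$ is a \emph{monoid} if it is closed under composition and $\sigma_1$ is the identity. A monoid is \emph{strongly connected} if for any two cells $i,i'$ there is a $\sigma\in\Sigma$ with $\sigma(i)=i'$. A partition of the cells is \emph{balanced} if every $\sigma\in\Sigma$ sends classes into classes. Its \emph{synchrony space} consists of the states in which cells of the same class are equal. Every admissible vector field is tangent to it.

\begin{definition}
A point $x_0$ is \emph{recurrent} for a vector field $X_0$ if it belongs to its own $\omega$-limit set. It is \emph{unclosable} in a class $\mathcal X$ of smooth vector fields if there are a neighborhood $\mathcal V$ of $x_0$, a compact set $\mathcal C$, an integer $r$ and an $\varepsilon_0>0$ such that no $X\in\mathcal X$ with $\|X-X_0\|_{C^r(\mathcal C)}<\varepsilon_0$ has a periodic orbit that meets $\mathcal V$.
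\end{definition}

\noindent Sections \ref{secmachine} to \ref{secrenorm} are devoted to the proof of the following theorem. We write $(y,z)\in\R\times\R^{l-1}$ for the coordinates normal to $\Delta=\R^d\times\{0\}$ in $\R^{d+l}$.

\begin{theorem}\label{main}
Let $d\ge7$ and $l\ge1$. There is a smooth, compactly supported vector field $X_0$ on $\R^{d+l}$ that commutes with $y\mapsto-y$ and with the orthogonal transformations of $z$, and that has a recurrent point in $\{y>0\}$ which is unclosable in the class of all smooth vector fields tangent to $\Delta$.
\end{theorem}

\noindent After a dilation, the support of $X_0$ and the set $\mathcal C$ are as small as we like. This gives the results announced in the introduction.

\begin{corollary}
There is a smooth vector field with an unclosable recurrent point in each of the following classes:
\begin{itemize}
\item[i)] The vector fields tangent to the boundary of a compact manifold of dimension at least $8$ with nonempty boundary. The point lies in the interior.
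\item[ii)] The vector fields that commute with a smooth involution whose fixed point set has a component of dimension at least $7$ and of positive codimension. The point is not fixed by the involution.
\end{itemize}
\end{corollary}
\begin{proof}
For i), take $l=1$ and place the half $y\ge0$ of $X_0$ in a boundary chart. A $C^r$-small smooth perturbation on the half space extends to one on the whole space. For ii), place $X_0$ in a chart in which the involution is $(y,z)\mapsto(-y,-z)$.
\end{proof}

\begin{theorem}[Failure of the closing lemma in networks]\label{networks}
Let $\Sigma$ be a strongly connected monoid. Assume that it has a balanced partition into $k<N$ classes of at most two cells each, and that $k\dim V\ge7$. Then some admissible vector field has a recurrent point that is unclosable in the class of admissible vector fields.
\end{theorem}
\begin{proof}
Let $\Delta$ be the synchrony space and let $\Gamma$ be the group generated by the transpositions of the two-cell classes. Choose $x^\circ\in\Delta$ with different values on different classes. Near $x^\circ$ we use the class averages as coordinates along $\Delta$, and the differences within the classes as normal coordinates $(y,z)$. Then the vector field $X_0$ of Theorem \ref{main} is $\Gamma$-equivariant. We place it in a neighborhood of $x^\circ$ so small that the state of a cell determines its class. It suffices to show that $X_0$ agrees there with some $\gamma_f$.

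Let $C$ and $D$ be classes. We claim that there is a list of $|D|$ maps $\sigma\in\Sigma$ such that, for each $i\in C$, the cells $\sigma(i)$ enumerate $D$. This is clear if $C$ or $D$ has one cell. Otherwise there are four maps $C\to D$: two bijections and two constants. Those that are restrictions of elements of $\Sigma$ must together send each cell of $C$ to each cell of $D$. So they include both bijections or both constants, which proves the claim.

Thus a fixed list of inputs, depending only on $C$, provides every $i\in C$ with a point of the $\Gamma$-orbit of $x$. The input $\sigma_1$ provides $x_i$. The state of the partner of $i$, if there is one, is the sum over $C$ minus $x_i$. By equivariance, $(X_0)_i(x)$ is therefore a smooth function $F_C$ of the inputs of $i$, the same for all $i\in C$. We put $f=\sum_C\chi_CF_C$, where $\chi_C$ is a cut-off function of the first input that recognizes the class $C$.
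\end{proof}

\begin{example}
Theorem \ref{networks} applies to two identical cells
$$\dot x_1=f(x_1,x_2),\qquad \dot x_2=f(x_2,x_1),$$
when $\dim V\ge7$. For such $V$ it applies to every strongly connected monoid network with a symmetry of order two, because the orbits of a symmetry form a balanced partition. It also applies to $N\ge8$ scalar cells with $\dot x_i=f(x_i,x_1,\ldots,x_N)$, for which $\Sigma$ consists of the identity and the constant maps.

The conclusion holds as well for $N\ge8$ scalar cells with symmetric all-to-all coupling. Here the admissible vector fields are the $S_N$-equivariant ones. One takes $\Delta=\{x_1=x_2\}$ and adds up the distinct translates of $X_0$ under $S_N$.
\end{example}

\section{A self-similar adding machine}\label{secmachine}
In this section we define the planar map that our flow will imitate. It depends on a small $\lambda>0$, a large integer $j$ and a small $\delta>0$, chosen in this order. We put
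$$\Lambda=\lambda^2\quad\mbox{and}\quad\eta=\Lambda\delta/10 .$$
The letter $C$ denotes constants that may depend on $\lambda$ only, and $C_0$ denotes absolute constants.

Let $e_0=(0,0)$, $e_1=(1,-2)$ and $e_2=(3,-3)$. For $i=3m+m'$ with $m,m'\in\{0,1,2\}$, we define the contractions
$$\psi_i(v)=t_i+\Lambda v,\qquad t_i=(1-\lambda)(e_m+\lambda e_{m'}),\qquad 0\le i\le8 .$$
Their attractor is the Cantor set
$$K=\Big\{(1-\lambda)\sum_{n\ge0}\lambda^ne_{m_n}\ \Big|\ m_n\in\{0,1,2\}\Big\}.$$
A point of $\psi_{i_1}\psi_{i_2}\cdots\psi_{i_n}K$ is said to have first \emph{digits} $i_1,\ldots,i_n$. The map $\psi_0$ fixes $0$ and $\psi_8$ fixes $p:=e_2$. The \emph{adding machine} $\alpha:K\to K$ is the minimal homeomorphism given by
$$\alpha(\psi_8^k\psi_i\,y)=\psi_0^k\psi_{i+1}\,y\quad(k\ge0,\ i\le7,\ y\in K),\qquad\alpha(p)=0 .$$
We call $k$ the \emph{level} of the point $\psi_8^k\psi_iy$, and we give $p$ the level $\infty$. Under iteration of $\alpha$, the first $n$ digits run cyclically through all $9^n$ words.

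\begin{lemma}\label{geometry}
For small $\lambda$ the following holds.
\begin{itemize}
\item[i)] If $w$ is a difference of two points of $\bigcup_{k\ge0}\Lambda^{-k}K$ and $\Pi\in[0,\infty)^2$, then $|w\pm\Pi|\ge\frac14\max(|w|,|\Pi|)$.
\item[ii)] If $\pi$ is one of the two coordinate functions and $z_0,z_1,z_2\in K$, then $|\pi(z_1-z_0)|\le4\,|\pi(z_0-2z_1+z_2)|$.
\end{itemize}
\end{lemma}
\begin{proof}
A nonzero difference is a multiple of $e_m-e_{m'}+O(\lambda)$ with $m\ne m'$, so its slope lies in $[-3,-\frac13]$. This proves i). For ii), let $n$ be the first index at which the expansions of $z_0,z_1,z_2$ are not all equal. Then $|\pi(z_1-z_0)|\le3\lambda^n$. The numbers $\pi(e_m-2e_{m'}+e_{m''})$ are integers, and they vanish only if $m=m'=m''$. Hence $|\pi(z_0-2z_1+z_2)|\ge(1-O(\lambda))\lambda^n$.
\end{proof}

\noindent Let $K'=\psi_0K\cup\ldots\cup\psi_7K$. For $k\in\Z$ we define the \emph{windows}
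$$W_k(r)=\psi_8^k\{u\in\R^2\,|\,\dist(u,K')\le r\}.$$
Fix $r_0>0$ so small that the images under the $\psi_8^k$ of the closed $r_0$-neighborhoods of $\psi_0K,\ldots,\psi_7K$ are pairwise disjoint and avoid $p$. There is then a smooth map $\Phi_0:\R^2\setminus\{p\}\to\R^2$ with $\Phi_0\circ\psi_8=\psi_0\circ\Phi_0$ that equals the translation $\psi_0^k\psi_{i+1}(\psi_8^k\psi_i)^{-1}$ on the neighborhood of $\psi_8^k\psi_iK$. Indeed, $\Phi_0(u)/|u-p|$ is a function on the torus $(\R^2\setminus\{p\})/\psi_8$, and we have prescribed it on disjoint closed sets. Note that $|\Phi_0(u)|\le C|u-p|$.

Next we choose smooth $\psi_8$-invariant functions $\chi,\beta:\R^2\setminus\{p\}\to[0,1]$ such that:
\begin{itemize}
\item $\chi=0$ on the windows $W_k(\eta/2)$, and $\chi=1$ outside the windows $W_k(\eta)$.
\item $\beta=1$ within distance $\eta$ of the points of $K'$ whose $(j+2)$-nd digit is $0$, and $\beta=0$ within distance $\eta$ of those whose $(j+2)$-nd digit is $1$.
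\end{itemize}
This is possible when $\delta$ is small. Our planar map is
\begin{equation}\label{Phi}
\Phi=\Phi_0+\Pi,\qquad \Pi(u)=\delta^{-2}\,|u-p|\,\chi(u)\,\big(\beta(u),\,1-\beta(u)\big).
\end{equation}
It satisfies $\Phi\circ\psi_8=\psi_0\circ\Phi$ and it equals $\alpha$ on $K\setminus\{p\}$. We call $\Pi$ the \emph{push}. All pushes point into the positive quadrant, so they cannot cancel each other, and they are transverse to $K$.

\begin{lemma}\label{escape}
For small $\delta$ the following holds.
\begin{itemize}
\item[i)] If $u$ lies in no window $W_k(\eta)$, then $|\Pi(u)|\ge\frac12\delta^{-2}|u-p|$ and $\dist(\Phi(u),K)\ge\frac15|\Pi(u)|$.
\item[ii)] If $\dist(u,K)\ge\delta/2$, then $\dist(\Phi(u),K)\ge2\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
The first inequality is clear. As $0\in K$, Lemma \ref{geometry} gives $\dist(\Pi(u),K)\ge\frac14|\Pi(u)|$, while $|\Phi_0(u)|\le C\delta^2|\Pi(u)|$. This proves i), and also ii) outside the windows. A window $W_k(\eta)$ with $k\ge0$ lies within $\eta$ of $K$. If $u\in W_k(\eta)$ with $k<0$, then $\Phi_0(u)$ is within $\Lambda^k\eta$ of a set $\Lambda^k\psi_{i+1}K$, whose distance to $K$ is at least $\Lambda^k/C$. Now apply Lemma \ref{geometry} again.
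\end{proof}

\section{Rigidity}\label{secrigid}
We now compose $\Phi$ with an affine perturbation of the identity. We show that an orbit can only stay near $K$ if both the perturbation and the distance to $K$ are much smaller than we assumed. For an affine map $\ell:\R^2\to\R^2$ we write $\|\ell\|=\max_{|v|\le10}|\ell(v)|$.

\begin{proposition}\label{rigid}
Let $\lambda$ be small, then $j$ large and then $\delta$ small. Let $\ell$ be affine with $\|\ell\|\le\delta$. Let $u_n\ne p$ and $v_n$, for $n\in\Z$, be points within distance $\delta$ of $K$ such that
\begin{equation}\label{pseudo}
|v_n-\Phi(u_n)|\le\delta^2\quad\mbox{and}\quad|u_{n+1}-v_n-\ell(v_n)|\le\delta^2 .
\end{equation}
Then $\|\ell\|\le\eta/4$. Moreover, after a shift of the index,
$$\dist(u_n,\psi_nK)\le\eta/4\quad\mbox{and}\quad\dist(v_n,\psi_{n+1}K)\le\eta/4,$$
where the subscripts of $\psi$ are read modulo $9$.
\end{proposition}
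\begin{proof}
Terms $O(\delta)$ and $O(\delta^2)$ may depend on $\lambda$ and $j$. Since $\eta$ is a fixed multiple of $\delta$, a term $O(\delta^2)$ is negligible compared to $\Lambda^j\eta$.

\medskip\noindent{\bf 1.} {\it The sequence follows the adding machine.} Put $\Pi_n=\Pi(u_n)$. We claim that $|\Pi_n|\le10\delta$ and that there are points $y_n\in K$, of level $k_n$, with
\begin{equation}\label{shadow}
|u_n-y_n|\le\Lambda^{k_n}\eta+\delta^2,\qquad v_n=\alpha(y_n)+(u_n-y_n)+\Pi_n+O(\delta^2).
\end{equation}
If $u_n\in W_k(\eta)$, then $k\ge0$, because the other windows are far from $K$. We let $y_n$ be a nearest point of $\psi_8^kK'$. Then (\ref{shadow}) holds, and the bound on $\Pi_n$ follows from Lemma \ref{geometry} i). If $u_n$ lies in no window, then Lemma \ref{escape} i) gives $|\Pi_n|\le10\delta$ and $|u_n-p|\le20\delta^3$, and we take $y_n=p$.

It follows that $y_{n+1}-\alpha(y_n)=O(\delta)$. So for small $\delta$ the points $y_{n+1}$ and $\alpha(y_n)$ have the same first $2j+2$ digits.

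\medskip\noindent{\bf 2.} {\it Summation over a block.} Call $n$ a \emph{node} if $k_n\ge j$. Nodes occur once every $J=9^j$ steps. For a node $n$, define $z,z'\in K$ by
$$\alpha(y_n)=\psi_0^jz\quad\mbox{and}\quad y_{n+J}=\psi_8^jz'.$$
The points $\alpha^\nu(\psi_0^jz)$ with $0\le\nu<J$ are the points $\psi_{i_1}\cdots\psi_{i_j}z$, and the last one is $\psi_8^jz$. For $0<\nu<J$, the map $\Phi_0$ acts at $u_{n+\nu}$ as the translation that takes $\alpha^{\nu-1}(\psi_0^jz)$ to $\alpha^\nu(\psi_0^jz)$. Hence $v_{n+\nu}=\alpha^\nu(\psi_0^jz)+O(\delta)$ and $\ell(v_{n+\nu})=\ell(\alpha^\nu(\psi_0^jz))+O(\delta^2)$. We add up (\ref{pseudo}) over the block, use (\ref{shadow}) at its two ends and divide by $\Lambda^j$. This gives
\begin{equation}\label{block}
\Big|\,z'-z-\Lambda^{-j}\sum_{\nu=0}^{J-1}\Pi_{n+\nu}-\ell_j(z)\Big|\le3\eta .
\end{equation}
Here, with $\bar e=\frac13(e_0+e_1+e_2)$,
\begin{equation}\label{ellj}
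\ell_j(z):=\Lambda^{-j}\sum_{i_1,\ldots,i_j}\ell(\psi_{i_1}\cdots\psi_{i_j}z)=9^j\big(\Lambda^{-j}\ell(\bar e)+D\ell\cdot(z-\bar e)\big).
\end{equation}

\noindent{\bf 3.} {\it The perturbation is small.} Let $E=\max_m|\ell_j(e_m)|$. As the $e_m$ are not collinear, $\|D\ell_j\|\le C_0E$. Fix $m\in\{0,1,2\}$ and let $\pi$ be the second coordinate. By step 1 there is a node $n$ at which the $(j+1)$-st digit of $y_n$ is $3m$, and the digits in positions $j+2,\ldots,2j+2$ are all $0$.

These last digits do not change during the $2J$ steps $n,\ldots,n+2J-1$, and all levels in these steps are at most $j$. At a step of level $k$, the value of $\beta$ is determined by the digit in position $k+j+2$. So $\beta=1$ throughout, and $\pi$ annihilates all the pushes in these two blocks.

Write $y_{n+tJ}=\psi_8^j\psi_{3m+t}z_t$ for $t=0,1,2$. In the block that starts at $n+tJ$, for $t=0,1$, we have $z=\psi_{3m+t+1}z_t$ and $z'=\psi_{3m+t+1}z_{t+1}$. This $z$ lies within $5\lambda$ of $e_m$. So (\ref{block}) yields
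$$|\Lambda\pi(z_{t+1}-z_t)-\pi\ell_j(e_m)|\le3\eta+C_0\lambda E\quad\mbox{for } t=0,1 .$$
Subtracting these two estimates bounds $\Lambda\pi(z_0-2z_1+z_2)$. Lemma \ref{geometry} ii) then shows that $|\pi\ell_j(e_m)|\le C_0(\eta+\lambda E)$. The same holds for the first coordinate, by using digits $1$ instead of $0$. Hence $E\le C_0\eta$ when $\lambda$ is small, and (\ref{ellj}) gives
\begin{equation}\label{ellsmall}
\|\ell\|\le C_0\,9^{-j}\eta .
\end{equation}

\noindent{\bf 4.} {\it The pushes are small.} We now know that $|\ell_j(z)|\le C_0\eta$ on $K$. Apply Lemma \ref{geometry} i) to (\ref{block}), for an arbitrary node. It shows that the sum of the pushes in the block has length at most $C_0\Lambda^j\eta$. As they all lie in the positive quadrant, $|\Pi_n|\le C_0\Lambda^j\eta$ for every $n$.

Finally, $k_n\ge1$ at every ninth step, and then $|u_n-y_n|\le\Lambda\eta+\delta^2\le\eta/8$. At the other steps $\Phi_0$ translates a neighborhood of $\psi_iK$ to one of $\psi_{i+1}K$. So in nine steps the distance to $K$ grows by at most $C_0(9^{-j}+\Lambda^j)\eta+O(\delta^2)$, which is less than $\eta/8$ for large $j$. Together with step 1 and (\ref{ellsmall}), this proves the proposition.
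\end{proof}

\noindent From now on $j$ and $\delta$ are fixed. So is $\lambda$, which we also take small compared to one absolute constant in Section \ref{secrenorm}.

\section{A vector field with two saddles}\label{secfield}
We now build $X_0$, first for $l=1$. Let $T=-\log\Lambda$, and let
$$a=\sqrt2,\qquad b=\sqrt{11},\qquad c=\sqrt{13}.$$
What matters is that $1,a,b,c$ are rationally independent, that $b,c>3$ and that $c>a$. We embed two disjoint boxes in $\Delta=\R^d$:
\begin{align*}
B_P&=\{(\xi,\theta,\zeta)\in\R^2\times(\R/T\Z)\times\R^{d-3}\ :\ |\xi|\le1,\ |\zeta|\le1\},\\
B_Q&=\{(w,\varphi,\zeta')\in\R^2\times\mathbb C\times\R^{d-4}\ :\ |w|\le R_1,\ |\varphi|\le1,\ |\zeta'|\le2\},
\end{align*}
where $R_1$ is large. Near $B_P\times[-2,2]$ and $B_Q\times[-1,1]$ respectively, we prescribe
\begin{align*}
&\dot\xi=\xi,&&\dot\theta=1,&&\dot\zeta=-b\zeta,&&\dot y=-ay,\\
&\dot w=-w,&&\dot\varphi=-(b+2\pi i/T)\varphi,&&\dot\zeta'=-b\zeta',&&\dot y=ay .
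\end{align*}
The first box contains a periodic orbit $P$ and the second an equilibrium $Q$. We write $\varphi=|\varphi|e^{2\pi i\theta'/T}$, so that $\dot\theta'=-1$.

The unstable manifold of $P$ leaves $B_P$ through the torus $\T=\{|\xi|=1,\ \zeta=0\}$. On it we use coordinates $(\vartheta,\theta)$, with $\xi=e^{i\vartheta}$. We embed $\T$ in the face $|\varphi|=1$ of $B_Q$ by
$$\iota:\quad w=e^{\theta}\,\Phi(p+e^{-\theta+i\vartheta}),\qquad\theta'=\theta,\qquad\zeta'=(\cos\vartheta,\sin\vartheta,0,\ldots,0).$$
The formula for $w$ is $T$-periodic in $\theta$ because $\Phi$ is self-similar.

\begin{lemma}\label{tube}
The vector field extends over a tube from $B_P$ to $B_Q$ so that it is odd in $y$ in the normal direction, independent of $y$ along $\Delta$, and has the following property. For small $\zeta$ and $y$, its flow takes the point $(\vartheta,\theta,\zeta,y)$ of the face $|\xi|=1$ to a point
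$$(w,\theta',\zeta',\,y\,e^{-a(\theta'-\theta)})$$
of the face $|\varphi|=1$. Here $(w,\theta',\zeta')=\iota(\vartheta,\theta)$ when $\zeta=0$. Moreover,
\begin{equation}\label{leaf}
e^{-\theta'}w=\Phi(p+e^{-\theta+i\vartheta})
\end{equation}
for all small $\zeta$, whenever $p+e^{-\theta+i\vartheta}\in K$.
\end{lemma}
\begin{proof}
The complement of the boxes in $\R^d$ is $2$-connected, so the inclusion of $\T$ and the map $\iota$ are homotopic in it. As $d\ge7$, we can take the homotopy to be an embedding of $\T\times[0,1]$ that follows the flow near its ends. We extend the vector field along the lines of this cylinder and then to a neighborhood in $\Delta$. Its flow extends $\iota$ to a diffeomorphism between neighborhoods of the two tori in their faces.

Near $K\setminus\{p\}$ the map $\Phi$ is a translation. So near the corresponding compact part of $\iota(\T)$, the level sets of $e^{-\theta'}w$ are transverse to $\iota(\T)$ and of complementary dimension. Choose a tubular neighborhood of $\iota(\T)$ whose fibres over this part lie in these level sets. Tubular neighborhoods are unique up to isotopy \cite{Hirsch}. We can therefore modify the vector field inside the tube so that it takes the discs $\{(\vartheta,\theta)=\mbox{constant}\}$ into these fibres. This gives (\ref{leaf}).

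Finally we put $\dot y=gy$ over the tube, where the function $g$ matches $-a$ and $a$ at the two ends and has integral $-a(\theta'-\theta)$ along each orbit.
\end{proof}

\noindent We use two cross-sections. The first is $D^{\rm in}=\{\theta=0\}$ near the point $\xi=0$, $\zeta=0$, $y=1$ of the stable manifold of $P$. It has coordinates $\xi$ and $s=(y-1,\zeta)$. The second is $D^{\rm out}=\{y=1\}$ near the unstable manifold of $Q$. It has coordinates $w$ and $s'=({\rm Im}\,\varphi,\pm{\rm Re}\,\varphi,\zeta')$, where the sign is chosen below. We call the flow map from $D^{\rm in}\setminus\{\xi=0\}$ to $D^{\rm out}$ the \emph{passage map}.

It is easily computed. An orbit that starts at $(\xi,y,\zeta)$ leaves $B_P$ at $\theta=-\log|\xi|$. It enters $B_Q$ at height $ye^{-a\theta'}$ and stays there for a time $\theta'-a^{-1}\log y$. So it arrives in $D^{\rm out}$ with
\begin{equation}\label{passage}
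w=y^{1/a}\,\Phi(p+\xi)+O(|\xi|^{1+b}),\qquad\theta'=a^{-1}\log y,\qquad s'=O(|\xi|^b).
\end{equation}
By (\ref{leaf}), the error term in $w$ vanishes when $p+\xi\in K$.

To close the loop, let $G_0$ be a radial embedding of $\R^2$ into the disc $|v|<11$ that is the identity on $|v|\le10$. Let $R_2=11+\sup_{|u-p|\le20}|\Phi(u)|$. Let $L$ be a large integer, to be chosen in Section \ref{secrenorm}. We join the top faces of the two boxes by a thin tube in $\{y\ge1\}$, so that the flow takes the disc $|w|\le2R_2\Lambda^L$, $|s'|\le2\Lambda^{2L}$ of $D^{\rm out}$ to $D^{\rm in}$, in constant time, by the \emph{gluing map}
\begin{equation}\label{gluing}
\xi=\Lambda^L\big(G_0(\Lambda^{-L}w)-p\big),\qquad s=s' .
\end{equation}
This is possible because any two embeddings of a disc with the same orientation are isotopic \cite{Hirsch}. The sign in $s'$ is chosen to match the orientations.

We add the mirror image of this tube in $\{y\le-1\}$, and extend to a compactly supported vector field that commutes with $y\mapsto-y$. When $l>1$ we add the equation $\dot z=-cz$, include $z$ in $s$ and $s'$, and cut off for large $|z|$. The gluing map then multiplies $z$ by a constant less than $1$. This defines $X_0$. Note that the passage map does not depend on $L$. We put $\rho=\Lambda^{L/4}$.

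\begin{lemma}\label{recurrent}
For large $L$, the vector field $X_0$ has a recurrent point $x_0\in D^{\rm in}$ with $p+\Lambda^{-L}\xi\in K$ and $|s|\le\rho/4$.
\end{lemma}
\begin{proof}
Put $u=p+\Lambda^{-L}\xi$ and consider the compact set
$$Z=\{u\in K,\ y=1,\ z=0,\ |s|\le\rho/4\}\subset D^{\rm in}.$$
By (\ref{passage}), an orbit from $Z$ with $u\ne p$ arrives in $D^{\rm out}$ with $w=\Lambda^L\alpha(u)$ and ${\rm Im}\,\varphi=0$. By (\ref{gluing}) it returns to $Z$, with $u$ replaced by $\alpha(u)$. This return map extends continuously to $u=p$, by sending these points to $u=0$, $s=0$. The extended map has a minimal set, which projects onto $K$. Take for $x_0$ a point of this set over some $u$ whose $\alpha$-orbit avoids $p$.
\end{proof}

\section{Normal forms and the passage map}\label{secnf}
Passages can take arbitrarily long, so continuous dependence on the vector field is not enough to control them. We use the following form of Sternberg's theorem \cite{Sternberg}, see \cite{IY} and \cite{Takens}. A hyperbolic linear vector field is \emph{nonresonant} if none of its eigenvalues is a sum of two or more eigenvalues, repetitions being allowed. For a linear map, sums are replaced by products.

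\begin{theorem}[Linearization with parameters]\label{sternberg}
Let $F_t$ be a $C^\infty$ family of local vector fields or diffeomorphisms, such that $F_0$ has a fixed point with a hyperbolic nonresonant linear part. Then for every $k$ there is a family of coordinate changes, of class $C^k$ in the variables and the parameter together, that makes $F_t$ linear on a fixed neighborhood of this point for all small $t$.
\end{theorem}

\noindent It applies to $X_0$ at $Q$, and to the Poincar\'e map of $P$ on $\{\theta=0\}$, because $1,a,b,c$ are rationally independent. We need the following consequence.

\begin{lemma}\label{charts}
Let $X_n$ be tangent to $\Delta$ and let $X_n\to X_0$ in $C^\infty$. Along a subsequence, there are charts that linearize $X_n$ on the box around $Q$, and its Poincar\'e map on the part of $\{\theta=0\}$ that stays in the box around $P$ for one revolution. They converge in $C^3$ to the original charts. In these charts $\Delta=\{y=0,z=0\}$, and the linear systems are block diagonal with respect to $(w,(\varphi,\zeta'),y,z)$ and $(\xi,\zeta,y,z)$ respectively.
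\end{lemma}
\begin{proof}
Let $F_n\to F_0$ be either the vector fields or the Poincar\'e maps, translated so that the fixed point is $0$. Recall that $F_0$ is linear. Cut off $F_n-F_0$ outside the box, and call the result $E_n$. If $\rho_n\to0$ slowly enough, then
$$Y_n=F_0+\rho_nE_n(\,\cdot\,/\rho_n)$$
still converges to $F_0$ in $C^\infty$.

A subsequence that converges fast enough lies in a smooth family. This is a standard device: if $\|Y_{n_i}-F_0\|_{C^i}\le2^{-i^2}$, take $F_0+\sum_i\kappa(2^it)(Y_{n_i}-F_0)$, with $\kappa$ a bump function supported in $(\frac34,\frac32)$ and $\kappa(1)=1$. So Theorem \ref{sternberg} gives linearizations $g_n$ of the $Y_n$ on a fixed neighborhood of $0$, which are bounded in $C^3$. We normalize them by $g_n(0)=0$ and $Dg_n(0)=I$. Then $\rho_n^{-1}g_n(\rho_n\,\cdot\,)$ linearizes $F_n$ on the whole box and converges to the identity in $C^3$.

The four blocks of $F_0$ have disjoint spectra. So a linear change close to the identity makes the linear system block diagonal. Now $\Delta$ is the graph $(y,z)=h_n(\cdot)$ of a $C^3$-small function of the other variables. As this graph is invariant, subtracting $h_n$ from $(y,z)$ commutes with the linear system. This straightens $\Delta$.
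\end{proof}

\noindent For $X_n$ we define the sections $D^{\rm in}$ and $D^{\rm out}$, their coordinates $(\xi,s)$ and $(w,s')$, the passage map and the gluing map by means of these charts. Given invertible $2\times2$ matrices $A$ and $B$, the \emph{level $k$ coordinates} are
$$u=p+A^{-k}\xi,\quad\hat s=\lambda^{-k}s\ \mbox{ on } D^{\rm in},\qquad v=B^{-k}w,\quad\hat s'=\Lambda^{-2k}s'\ \mbox{ on } D^{\rm out}.$$
The next result says that, in these coordinates, all levels look like the planar model.

\begin{proposition}\label{levels}
Let $\varepsilon>0$, let $L$ be sufficiently large, and let $X_n\to X_0$ be a sequence as provided by Lemma \ref{charts}. There are matrices $A=A_n$ and $B=B_n$, converging to $\Lambda I$, such that the following holds for all large $n$.
\begin{itemize}
\item[i)] For every $k\ge L$, in level $k$ coordinates, the passage map is defined for $0<|u-p|\le20$ and $|s|\le\rho$. It is $\varepsilon$-close to $(u,\hat s)\mapsto(\Phi(u),0)$ in $C^0$ on this set, and in $C^2$ on the part where $u\in W_0(\eta/2)$.
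\item[ii)] In level $L$ coordinates, the gluing map is $\varepsilon$-close in $C^2$ to $(v,\hat s')\mapsto(G_0(v),0)$ on $|v|\le R_2$, $|\hat s'|\le1$. Its image lies in $|s|\le\rho/2$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $A^{-1}$ be the $\xi$-block of the linear Poincar\'e map of $X_n$ and let $\mu$ be its multiplier in the $y$-direction. Near $Q$, let $\dot w=-Dw$ and $\dot y=a'y$. We put
$$T'=-(\log\mu)/a'\quad\mbox{and}\quad B=e^{-T'D}.$$
As $n\to\infty$ we have $A\to\Lambda I$, $\mu\to\Lambda^a$, $a'\to a$ and $D\to I$, and hence $B\to\Lambda I$.

Let $u$ range over a compact annulus around $p$, and let $|s|\le\frac12$. Fix an integer $k_0$ that is large in terms of the annulus. After $k-k_0$ revolutions near $P$, the coordinate $\xi$ has become $A^{k_0}(u-p)$. The coordinate $y$ has been multiplied by $\mu^{k-k_0}$, while $\zeta$ and $z$ have become exponentially small compared to $\mu^k$.

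From there the orbit reaches the box around $Q$ in bounded time, by a map that converges in $C^3$ as $n\to\infty$. This map sends $\Delta$ into $\Delta$. Its $y$-component therefore has the form
\begin{equation}\label{key}
y\,g_1+z\cdot g_2,
\end{equation}
where $g_1>0$ and $g_2$ converge in $C^2$. So the orbit arrives with coordinates $\tilde w(u,s)$ and $y=\mu^k\tilde g(u,s)$. Here $\tilde w$ and $\tilde g$ converge in $C^2$ as $k,n\to\infty$, the limit of $\tilde g$ is positive, and the remaining coordinates are bounded in $C^2$.

The orbit then needs the time $kT'+\tau$, with $\tau=-(\log\tilde g)/a'$, to reach $D^{\rm out}$. There
$$v=e^{-\tau D}\tilde w\quad\mbox{and}\quad\|s'\|_{C^2}=O(\Lambda^{3k}).$$
Thus $(u,s)\mapsto(v,\hat s')$ converges in $C^2$ as $k,n\to\infty$. The limit does not depend on the sequence $X_n$, so by (\ref{passage}) it is $(y^{1/a}\Phi(u),0)$. Where $|s|\le\rho$ we have $|y-1|\le\rho$, and passing from $s$ to $\hat s$ multiplies the $s$-derivatives by at most $\lambda^k$.

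We apply this first to the constant sequence $X_0$. It shows that for large $L$ the passage map of $X_0$ satisfies the estimates of i) on the annulus, with $\varepsilon/2$, for all $k\ge L$. For a general sequence, the estimates hold when $k$ and $n$ are both large. For the finitely many remaining $k\ge L$ they hold for large $n$ by continuous dependence.

It remains to treat points $u$ very close to $p$. Such a point lies in the annulus $\Lambda/2\le|u-p|\le1$ of some level $k+i$, with $i$ large. In level $k$ coordinates its image is then $O((2\Lambda)^i)$, and so is $\Phi(u)$. So one annulus, depending on $\varepsilon$, suffices for i).

Statement ii) holds for $X_0$ and large $L$ by (\ref{gluing}). It follows for large $n$ by continuous dependence.
\end{proof}

\begin{remark}
Formula (\ref{key}) is where the invariance of $\Delta$ is used. A general perturbation would add a term to it that does not vanish with $y$ and $z$. Such a term overwhelms $\mu^k$ at all deep levels.
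\end{remark}

\section{Renormalization}\label{secrenorm}
Let $X=X_n$ satisfy the conclusions of Proposition \ref{levels}, with $A$ and $B$ within $\varepsilon$ of $\Lambda I$. By a \emph{passage} we mean a piece of orbit from an \emph{input} in $D^{\rm in}$, with $\xi\ne0$ and $|s|\le\rho/2$, to its \emph{output} in $D^{\rm out}$.

Let $\mathcal B=\{|v|\le10,\ |\hat s'|\le1\}$. For a $C^2$ map $G=(G^u,G^s)$ from $\mathcal B$ to $(u,\hat s)$-space we put
$$\ell_G(v)=G^u(0,0)+\partial_vG^u(0,0)\,v-v,\qquad \nu(G)=\sup_{\mathcal B}\max\big(\|D^2G\|,\|\partial_{\hat s'}G\|,\|DG^s\|\big).$$
By Taylor's formula,
\begin{equation}\label{taylor}
|G^u(v,\hat s')-v-\ell_G(v)|\le C_0\,\nu(G)\quad\mbox{on }\mathcal B .
\end{equation}

\begin{definition}
Let $k\ge L$. A cyclically ordered, nonempty finite set of passages is a \emph{$k$-cycle} if the following holds in level $k$ coordinates. The $u$-components of the inputs and the $v$-components of the outputs lie within $\delta$ of $K$. Moreover, there is a $C^2$ map $G$ on $\mathcal B$ with $\|\ell_G\|\le\delta$ and $\nu(G)\le\delta^3$ that sends the output of each passage to the input of the next.
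\end{definition}

\begin{lemma}\label{renormalize}
If $\varepsilon$ is small enough, then for every $k\ge L$, every ninth passage of a $k$-cycle, starting from a suitable one, forms a $(k+1)$-cycle. In particular, the length of a $k$-cycle is nine times that of a $(k+1)$-cycle.
\end{lemma}
\begin{proof}
By Proposition \ref{levels} i) and (\ref{taylor}), the inputs and outputs of the $k$-cycle satisfy the hypotheses of Proposition \ref{rigid} with $\ell=\ell_G$. So $\|\ell_G\|\le\eta/4$, and the inputs lie within $\eta/4$ of $\psi_0K,\ldots,\psi_8K$ in cyclic order. We keep the passages whose input is near $\psi_8K$. Their outputs are within $\eta/4$ of $\psi_0K$.

The level $k$ and level $k+1$ coordinates are related by
$$Z^{\rm in}(u,\hat s)=(p+A^{-1}(u-p),\lambda^{-1}\hat s)\quad\mbox{and}\quad Z^{\rm out}(v,\hat s')=(Bv,\Lambda^2\hat s'),$$
where $Z^{\rm in}$ passes from level $k$ to level $k+1$, and $Z^{\rm out}$ from level $k+1$ to level $k$. So at level $k+1$, the inputs and outputs that we keep lie within $\eta/(2\Lambda)+C\varepsilon\le\delta$ of $K$.

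The other eight inputs lie well inside $W_0(\eta/2)$, where $\Phi$ is a translation. For $0\le i\le7$ we cut off the difference between the passage map and $(u,\hat s)\mapsto(u+t_{i+1}-t_i,0)$. This gives maps $F_i$, defined for all $(u,\hat s)$, that agree with the passage map where $\dist(u,\psi_iK)\le\eta/4$ and $|s|\le\rho/2$. They are $\varepsilon'$-close in $C^2$ to these affine maps, where $\varepsilon'$ is a multiple of $\varepsilon$ that depends only on $\eta$. (The cut-off in $\hat s$ is harmless, as $\rho\lambda^{-k}\ge1$.) We put
$$H=G\circ F_7\circ G\circ\cdots\circ F_0\circ G\quad\mbox{and}\quad G'=Z^{\rm in}\circ H\circ Z^{\rm out}.$$
The map $G'$ is defined on all of $\mathcal B$, because the intermediate points stay in $\mathcal B$. It sends the output of each passage that we keep to the input of the next one.

The first derivatives of $G$ and the $F_i$ have norm at most $2$. So the chain rule gives $\nu(H)\le C_0(\delta^3+\varepsilon')$ on $Z^{\rm out}(\mathcal B)$. The rescaling multiplies $D^2H$ and $\partial_{\hat s'}H$ by at most $C_0\Lambda$, and $DH^s$ by at most $C_0\lambda$. Hence
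$$\nu(G')\le C_0\lambda(\delta^3+\varepsilon')\le\delta^3,$$
provided that $\lambda$ was chosen small compared to the absolute constant $C_0$, and $\varepsilon'\le\delta^3$.

Finally, the eight translations add up to $t_8-t_0=(1-\Lambda)p$, and each of the nine factors $G$ moves a point by at most $\eta/4+C_0\delta^3$. So $H^u(v,0)$ is within $3\eta$ of $v+(1-\Lambda)p$. It follows that
$$|G'^u(v,0)-v|\le6\eta/\Lambda+C\varepsilon=\tfrac35\delta+C\varepsilon\quad\mbox{for }|v|\le10 .$$
By (\ref{taylor}), this gives $\|\ell_{G'}\|\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\varepsilon$ as in Lemma \ref{renormalize}, and much smaller than $\delta^3$. Choose $L$ as in Lemma \ref{recurrent} and Proposition \ref{levels}. This fixes $X_0$ and its recurrent point $x_0$. Let $\mathcal C$ be a large ball. Let $\mathcal V$ be a small flow box around $x_0$, whose orbits cross $D^{\rm in}$ where $\dist(u,K)<\delta/4$ and $|s|<\rho/3$, in the level $L$ coordinates of $X_0$.

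Suppose that $x_0$ is not unclosable. Then there are vector fields $X_n$, tangent to $\Delta$ and converging to $X_0$ in $C^\infty(\mathcal C)$, that have a periodic orbit through $\mathcal V$. We pass to the subsequence of Lemma \ref{charts}, take $n$ large and work in the level $L$ coordinates of $X_n$.

The periodic orbit crosses $D^{\rm in}$ at a point with $\dist(u,K)<\delta/2$ and $|s|\le\rho/2$. It does not meet the stable manifold $\xi=0$ of $P$. So by Proposition \ref{levels} it consists of finitely many passages with $|u-p|\le20$, joined by the gluing map.

If an input had $\dist(u,K)\ge\delta/2$, then so would all later inputs, by Lemma \ref{escape} ii), Proposition \ref{levels} and the definition of $G_0$. By periodicity this does not happen. Hence all inputs lie within $\delta/2$ of $K$, and all outputs within $\delta$. As $G_0$ is the identity on $|v|\le10$, the passages form an $L$-cycle, with $G$ the gluing map.

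By Lemma \ref{renormalize}, the number of these passages is divisible by every power of $9$. This is a contradiction.
\end{proof}

\begin{remark}
The integer $r$ cannot be $1$. Pugh's perturbation is supported near a finite piece of the orbit of $x_0$, and hence away from $\Delta$.

On the other hand, $x_0$ is not an exceptional point. The minimal set in the proof of Lemma \ref{recurrent} carries an invariant probability measure, which projects to the Haar measure of the adding machine. Points of level $k$ have measure $8\cdot9^{-k-1}$ and return time $O(k)$, so the mean return time is finite. Thus $X_0$ has an invariant probability measure that gives positive mass to $\mathcal V$. It is not a weak limit of periodic measures of vector fields that are tangent to $\Delta$ and converge to $X_0$ in $C^r$.
\end{remark}

\end{document}
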